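# Relative geometric Bogomolov conjecture in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the function field analogue of the relative Bogomolov conjecture for subvarieties of the universal abelian variety, in every characteristic larger than a constant depending only on the relative dimension and the degree. No condition is imposed on the height of the subvariety, on reduction types, or on endomorphisms. The proof also gives a height gap, with constants independent of the characteristic, for subvarieties that need not lie in one fiber.

## 1. Introduction

### 1.1. Relative geometric Bogomolov conjecture

Throughout, $k$ is an algebraically closed field of characteristic different from $3$, and $K$ is the function field of a normal projective $k$-variety $\mathfrak B$ of positive dimension. Heights over an algebraic closure $\overline K$ are taken with respect to a fixed ample line bundle $\mathcal H$ on $\mathfrak B$; see [La].

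Let $\mathfrak A_g$ be the total space of the universal principally polarized abelian variety of dimension $g$ with level-$3$ structure. It is quasi-projective over $\mathbb Z[1/3]$ by [MFK], and we fix an immersion of it into some $\mathbb P^N$. We put $\mathfrak A_0=\operatorname{Spec}\mathbb Z[1/3]$. A geometric point of $\mathfrak A_g$ is written $z=(A,x)$, where $x$ is a point of the abelian variety $A$; the polarization $\lambda$ and the level structure are omitted.

Let $\mathcal L$ be the pull-back of the Poincaré bundle by $(\mathrm{id},\lambda)$. It is even, rigidified and relatively ample. For $z=(A,x)\in\mathfrak A_g(\overline K)$, let $\widehat h(z)$ be the canonical height of $x$ for $\mathcal L|_A$, and let $h(z)$ be the Weil height in $\mathbb P^N$.

Let $X$ be a closed subvariety of $\mathfrak A_g\otimes\overline K$. We write $\deg X$ for the degree of its closure in $\mathbb P^N$, and $h(X)$ for the Weil height of the Chow point of that closure. We say that $X$ *has dense small points* if $\{z\in X(\overline K)\mid \widehat h(z)\le\epsilon\}$ is dense in $X$ for every $\epsilon>0$.

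When $X$ lies in a single abelian variety, the subvarieties with this property are described by Yamaki's geometric Bogomolov conjecture. Gubler [Gu] proved it in the totally degenerate case. Yamaki reduced it to nowhere degenerate abelian varieties with trivial trace and settled several low-dimensional cases; see [Ya]. It was then proved in characteristic $0$ in [GH1, CGHX], and in general by Xie and Yuan [XY]. Uniform versions in arbitrary characteristic are due to Yuan [Yu] for curves in their Jacobians and to Lin, Lu and Yap [LLY] in general.

The relative problem allows the abelian variety to move along $X$. Over $\overline{\mathbb Q}$ it was posed by Zhang [Zh] and, in general form, by Dimitrov, Gao and Habegger [DGH2, Conjecture 1.2]. DeMarco and Mavraki [DM] and Kühne [Kü] treated fibered products of elliptic curves, and Gao and Habegger [GH2] proved the corresponding statement for torsion points. These works are in characteristic $0$.

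Over a function field, the statement has to allow for subvarieties defined over $k$. Let $\Omega$ be an algebraic closure of the function field of $X$, and let $(A,x)\in\mathfrak A_g(\Omega)$ be the geometric generic point of $X$.

- $X$ is *generating* if $x$ lies in no proper algebraic subgroup of $A$.
- A *quotient* of $X$ is the closure $X'\subset\mathfrak A_{g'}\otimes\overline K$ of a point $(A',q(x))\in\mathfrak A_{g'}(\Omega)$, where $q:A\to A'$ is a surjective homomorphism. We do not require $q$ to respect polarizations or level structures.
- $X$ is *constant* if it is the base change of a subvariety of $\mathfrak A_g\otimes k$.

The function field form of the conjecture reads as follows.

**Conjecture 1.1.** *Let $X\subset\mathfrak A_g\otimes\overline K$ be a generating closed subvariety with dense small points. Then $X$ has a constant quotient $X'\subset\mathfrak A_{g'}\otimes\overline K$ such that*
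$$\dim X-\dim X'\ge g-g'.$$

If the only constant quotient is $\mathfrak A_0$, the conclusion is $\dim X\ge g$, as in [DGH2]. If $X$ lies in one fiber, one recovers the geometric Bogomolov conjecture.

### 1.2. Results

Our main theorem proves Conjecture 1.1 when the characteristic is large compared with the degree.

**Theorem 1.2.** *For all integers $g\ge0$ and $\delta\ge1$ there is an integer $p_0=p_0(g,\delta)$ with the following property. If $\operatorname{char}k=0$ or $\operatorname{char}k>p_0$, then Conjecture 1.1 holds for every $X\subset\mathfrak A_g\otimes\overline K$ with $\deg X\le\delta$.*

The bound $p_0$ depends neither on $K$ nor on $h(X)$. A model of $X$ over $\mathfrak B$ may have arbitrarily large degree over $k$, and it is not assumed to lift to characteristic $0$.

If $A$ is simple, every quotient has $g'=0$ or $g'=g$. This gives an analogue of Zhang's conjecture over bases of any dimension less than $g$.

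**Corollary 1.3.** *Under the assumptions of Theorem 1.2, suppose that $A$ is simple, that $x$ is not torsion, and that $\dim X<g$. If $X$ has dense small points, then some isogeny carries $(A,x)$ to the generic point of a constant subvariety.*

The proof also gives a quantitative statement. Call $X$ *primitive* if it is generating and every quotient $X'\subset\mathfrak A_{g'}\otimes\overline K$ satisfies both of the following conditions:

- (a) if $g'>0$, then $\dim X'>0$;
- (b) if $g'<g$, then $\dim X-\dim X'<g-g'$.

**Theorem 1.4.** *For all $g,\delta\ge1$ there are integers $p_0,e$ and a real number $c>0$ with the following property. Suppose that $\operatorname{char}k=0$ or $\operatorname{char}k>p_0$. Let $X\subset\mathfrak A_g\otimes\overline K$ be primitive with $\deg X\le\delta$. Then there is a hypersurface $Z\not\supset X$ of degree at most $e$ such that*
$$\widehat h(z)\ge c\,\bigl(h(X)+h(z)\bigr)\qquad\text{for all } z\in (X\setminus Z)(\overline K).$$

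Inside a single fiber, primitivity corresponds to the hypotheses of the gap principle of [GGK, LLY]: $X$ generates the fiber and has finite stabilizer. Theorem 1.4 extends that principle, in large characteristic, to subvarieties along which the abelian variety moves.

We do not prove Conjecture 1.1 in full. In each degree finitely many characteristics are left out, and we do not compute $p_0$. Characteristic $0$ is included because the proof covers it. There the qualitative statement is close to the results of [Ga, DGH1], and our contribution is the case of positive characteristic.

The Betti map is not available in characteristic $p$, so we use it only at characteristic $0$ points of a Hilbert scheme over $\mathbb Z$. The key step shows that a high fiber power of a family of primitive subvarieties is non-degenerate, also in the directions of the parameter space. We then express the resulting height inequality by one section of a line bundle over $\mathbb Z$, which controls all function fields at once.

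The use of fiber powers follows [Ga, Theorem 1.3], [DGH1] and [GGK], where each member of the family lies in one abelian variety. Positivity over $\mathbb Z$ is used to obtain bounds independent of the characteristic in [Yu].

## 2. Proof

Varieties are integral. The notions of generating subvariety, quotient and primitive subvariety will be used over any algebraically closed field of characteristic different from $3$.

### 2.1. Powers of a primitive subvariety

In this subsection all fields lie in a large algebraically closed field $\mathbb U$ of characteristic $0$. For subfields $F_1,F_2$, we write $F_1F_2$ for the algebraic closure of their compositum.

Let $A$ be an abelian variety over $\mathbb U$ and let $x\in A(\mathbb U)$. Homomorphisms, polarizations, torsion points and algebraic subgroups are unchanged under extensions of algebraically closed fields of characteristic $0$. Hence $(A,x)$ is defined over an algebraically closed subfield $F$ if and only if its moduli point, for any choice of polarization and level-$3$ structure, is $F$-rational. In particular there is a smallest such subfield, which we denote by $\langle A,x\rangle$.

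For a homomorphism $f:A\to A'$ we have:

- **(F1)** if $f$ is surjective, then $\langle A',f(x)\rangle\subset\langle A,x\rangle$;
- **(F2)** if $f$ has finite kernel, then $\langle A,x\rangle\subset\langle A',f(x)\rangle$.

Indeed, (F1) holds because $\ker f$ is defined over $\langle A,x\rangle$. For (F2), the pair $(f(A),f(x))$ is defined over $\langle A',f(x)\rangle$. Apply (F1) to an isogeny $f(A)\to A$ sending $f(x)$ to $nx$ with $n\geq 1$, and note that $\langle A,nx\rangle=\langle A,x\rangle$.

If $B$ is an abelian subvariety of $A$, we also write $x$ for the image of $x$ in $A/B$. The following is our input from the theory of the Betti map.

**Theorem 2.1** ([Ga, Theorem 1.1] and [DGH1, Theorem 1.6])**.** *Let $Y$ be a smooth quasi-projective variety over $\overline{\mathbb Q}$, and let $\sigma:Y\to\mathfrak A_G$ be a morphism with $G\geq1$. Let $(\mathbf A,\mathbf x)$ be the image of the geometric generic point. Assume that:*

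$(\ast)$ *$\mathbf x$ lies in no proper algebraic subgroup of $\mathbf A$, and every abelian subvariety $\mathbf B\subset\mathbf A$ satisfies*
$$\dim\mathbf B+\operatorname{trdeg}_{\mathbb Q}\langle\mathbf A/\mathbf B,\mathbf x\rangle\ge\dim Y.$$

*Then, for any immersion of $Y$ into a projective space, there are $c_1>0$ and $c_2\ge0$ such that the heights over $\overline{\mathbb Q}$ satisfy $\widehat h(\sigma(y))\ge c_1h(y)-c_2$ on a dense open subset of $Y$.*

Here Gao's theorem shows that, under $(\ast)$, the tautological section over $Y$ has Betti rank $2\dim Y$. The theorem of Dimitrov, Gao and Habegger gives the inequality for such a section.

We now prove the key lemma.

**Lemma 2.2.** *Let $g\ge1$, and let $X\subset\mathfrak A_g\otimes F$ be primitive, where $F$ is the algebraic closure of the field of definition of $X$. Let $z_i=(A_i,x_i)$, $1\le i\le m$, be generic points of $X$ that are independent over $F$. Put*
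$$\mathbf A=A_1\times\dots\times A_m,\qquad \mathbf x=(x_1,\dots,x_m),\qquad E=F\langle z_1\rangle\cdots\langle z_m\rangle .$$
*If $m$ is large enough, then $\mathbf x$ lies in no proper algebraic subgroup of $\mathbf A$, and every abelian subvariety $\mathbf B\subset\mathbf A$ satisfies*
$$\operatorname{trdeg}\bigl(E/\langle\mathbf A/\mathbf B,\mathbf x\rangle\bigr)\le\dim\mathbf B. \tag{2.1}$$

*Proof.* Suppose that $\mathbf x$ lies in a proper algebraic subgroup. Then there are a simple abelian variety $A'\neq0$ and homomorphisms $f_i:A_i\to A'$, not all zero, with $\sum f_i(x_i)=0$. We may assume $f_m\ne0$. Since $X$ is generating, some $f_i$ with $i<m$ is also nonzero.

By (F1), the pair
$$(A',f_m(x_m))=\Bigl(A',-\sum_{i<m}f_i(x_i)\Bigr)$$
is defined both over $F\langle z_m\rangle$ and over $F\langle z_1\rangle\cdots\langle z_{m-1}\rangle$. These fields intersect in $F$. Composing $f_m$ with an isogeny onto a principally polarized abelian variety gives a quotient of $X$ of dimension $0$, contrary to (a). This proves the first assertion.

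Next we choose $m$. Take $d$ such that the closure $\overline X\subset\mathbb P^N$ is cut out, as a scheme, by forms of degree $d$. Let $m_0$ be the dimension of the space of all forms of degree $d$, and let $V_j$ be the subspace of forms over $\mathbb U$ vanishing at $z_1,\dots,z_j$.

The point $z_{j+1}$ is generic in $X$ over a field over which $V_j$ is defined. Hence $V_{j+1}\subsetneq V_j$ unless all forms in $V_j$ vanish on $X$. It follows that $V_{m_0}$ cuts out $\overline X$, so
$$F\subset\langle z_1\rangle\cdots\langle z_{m_0}\rangle. \tag{2.2}$$
The same holds for any $m_0$ of the $z_i$. Put $t=\operatorname{trdeg}_{\mathbb Q}F$, and let $m\ge m_0+gt$.

Fix $\mathbf B$, and put $Q=\langle\mathbf A/\mathbf B,\mathbf x\rangle$. The following construction applies to any ordering of the indices. Let $\mathbf B_j$ be the projection of $\mathbf B$ to $A_1\times\dots\times A_j$. Let $G_j\subset A_j$ be the identity component of the kernel of $\mathbf B_j\to\mathbf B_{j-1}$. Then
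$$\dim\mathbf B=\sum_j\dim G_j.$$
Put $P_j=Q\langle z_1\rangle\cdots\langle z_j\rangle$. Then $P_0=Q$, and $P_m=E$ by (2.2).

The natural homomorphism
$$A_1\times\dots\times A_{j-1}\times(A_j/G_j)\longrightarrow (A_1\times\dots\times A_{j-1})\times\bigl((A_1\times\dots\times A_j)/\mathbf B_j\bigr)$$
has finite kernel. Its target, together with the image of $(x_1,\dots,x_j)$, is defined over $P_{j-1}$, because the last factor is a quotient of $\mathbf A/\mathbf B$. By (F2) and (F1),
$$\langle A_j/G_j,x_j\rangle\subset P_{j-1}. \tag{2.3}$$

The transcendence degree of $F\langle A_j/G_j,x_j\rangle$ over $F$ is the dimension of a quotient of $X$ in $\mathfrak A_{g-\dim G_j}$. Therefore (2.3) and condition (b) give
$$\operatorname{trdeg}(FP_j/FP_{j-1})\le
\begin{cases}\dim G_j-1&\text{if }G_j\ne0,\\ 0&\text{if }G_j=0.\end{cases} \tag{2.4}$$

First, suppose that $\dim\mathbf B\ge gt$. Then at least $t$ of the $G_j$ are nonzero. Summing (2.4) gives $\operatorname{trdeg}(E/FQ)\le\dim\mathbf B-t$. Since $\operatorname{trdeg}(FQ/Q)\le t$, we obtain (2.1).

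Now suppose that $\dim\mathbf B<gt$. Up to isogeny, $\mathbf A/\mathbf B$ is obtained from $\mathbf A$ by deleting fewer than $gt$ simple factors. Thus at least $m_0$ of the $A_j$ are quotients of $\mathbf A/\mathbf B$, and these are defined over $Q$. Order the indices so that they are $A_1,\dots,A_{m_0}$.

For $j\le m_0$, both $A_j$ and $G_j$ are defined over $P_{j-1}$. By (2.3), the point $x_j$ lies in a fiber of $A_j\to A_j/G_j$ over a $P_{j-1}$-rational point. Hence
$$\operatorname{trdeg}(P_j/P_{j-1})\le\dim G_j.$$
For $j>m_0$ we have $F\subset P_{j-1}$ by (2.2), so the same inequality follows from (2.4). Summing over $j$ proves (2.1). $\square$

### 2.2. Height inequalities over the integers

Let $W$ be a projective $\mathbb Z$-scheme with a line bundle $M$, and let $w\in W(\overline K)$ be defined over a finite extension $K'$ of $K$. Then $w$ extends to the normalization of $\mathfrak B$ in $K'$, outside a closed subset of codimension at least $2$. Put
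$$h_M(w)=\deg_{\mathcal H}(w^*M)/[K':K].$$
This is a Weil height. It is additive in $M$ and functorial in $W$, with no error term. It is nonnegative if a positive power of $M$ has a section that does not vanish at $w$. We write tensor products additively.

**Lemma 2.3.** *Let $Y$ be an integral scheme, flat and quasi-projective over $\mathbb Z[1/3]$. Let $\sigma:Y\to\mathfrak A_G$, with $G\geq1$, and $\varphi:Y\to\mathbb P^a$ be morphisms. Suppose that $(\ast)$ holds for the irreducible components of $Y\otimes\overline{\mathbb Q}$. Then there are $c_0>0$ and a dense open subscheme $U\subset Y$ such that*
$$\widehat h(\sigma(y))\ge c_0\,h(\varphi(y))$$
*for every $(k,\mathfrak B,\mathcal H)$ and every $y\in U(\overline K)$.*

*Proof.* Let $\pi:\mathcal A\to Y$ be the abelian scheme and $s$ the section given by $\sigma$. After shrinking $Y$, we may assume that $Y$ is smooth over $\mathbb Z$ and that a basis of $\pi_*(\mathcal L^{\otimes4})$ embeds $\mathcal A$ in $\mathbb P^b\times Y$.

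Choose an integral projective compactification $\overline Y$ over $\mathbb Z$ such that $\varphi$ extends to $\overline Y$ and $\overline Y\setminus Y$ is the support of an effective Cartier divisor $\Delta$. Choose a very ample $H$ on $\overline Y$ such that $H-\Delta$ and $H-\varphi^*\mathcal O(1)$ are globally generated. Let $\overline{\mathcal A}$ be the closure of $\mathcal A$ in $\mathbb P^b\times\overline Y$, and let $L$ be the pull-back of $\mathcal O_{\mathbb P^b}(1)$. We keep the letters $H$ and $\Delta$ for their pull-backs.

We first prove the Silverman–Tate comparison with a constant independent of $K$. Let $\Gamma\subset\overline{\mathcal A}\times_{\overline Y}\overline{\mathcal A}$ be the closure of the graph of $[2]$. The bundle $M=\mathrm{pr}_2^*L-4\,\mathrm{pr}_1^*L$ on $\Gamma$ is trivial over $Y$. Hence, for a large integer $C$, each of $C\Delta+M$ and $C\Delta-M$ has a section that vanishes nowhere over $Y$. For $P\in\mathcal A(\overline K)$ this gives
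$$|h_L(2P)-4h_L(P)|\le C\,h_\Delta(\pi(P))\le C\,h_H(\pi(P)).$$
Tate's telescoping sum yields
$$|4\widehat h(P)-h_L(P)|\le C\,h_H(\pi(P)). \tag{2.5}$$
The same argument proves (2.5) for heights over $\overline{\mathbb Q}$, up to a bounded term.

By Theorem 2.1, there is $c_1>0$ such that $4\widehat h(s(y))\ge c_1h_H(y)-O(1)$ for the $\overline{\mathbb Q}$-points of a dense open subset $V\subset Y\otimes\overline{\mathbb Q}$. Fix an integer $n$ with $c_1n^2\ge2C+2$. Applying (2.5) to $ns(y)$, we find that
$$h_L(ns(y))-(C+2)h_H(y)$$
is bounded below on $V(\overline{\mathbb Q})$.

Let $Y_n\subset\overline{\mathcal A}$ be the closure of the section $ns$. It contains $Y$ as an open subscheme. A line bundle of negative degree on a projective curve over $\overline{\mathbb Q}$ has height unbounded below on every dense open subset. Thus $L-(C+2)H$ has nonnegative degree on every curve in $Y_n\otimes\overline{\mathbb Q}$ that meets $V$.

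By [BDPP, Theorem 0.2], a line bundle on a smooth complex projective variety is pseudo-effective if it has nonnegative degree on the general member of every covering family of curves. Applying this to resolutions of the components of $Y_n\otimes\overline{\mathbb Q}$, we see that $L-(C+2)H$ is pseudo-effective on each component. Since $H$ is big there, $L-(C+1)H$ is big on $Y_n\otimes\mathbb Q$.

A positive multiple of $L-(C+1)H$ therefore has a nonzero section on $Y_n\otimes\mathbb Q$. After multiplication by a nonzero integer, it extends to $Y_n$. Let $U\subset Y$ be the complement of its zero locus. For any $K$ and any $y\in U(\overline K)$, we then have $h_L(ns(y))\ge(C+1)h_H(y)$. By (2.5),
$$4n^2\,\widehat h(\sigma(y))\ge h_H(y)\ge h(\varphi(y)).$$
Thus we may take $c_0=1/(4n^2)$. $\square$

### 2.3. Proof of the main theorems

Fix $g\ge1$ and $\delta$. In the Hilbert scheme of $\mathbb P^N_{\mathbb Z[1/3]}$, consider the geometrically integral subschemes of degree at most $\delta$ that lie in the closure of $\mathfrak A_g$ and meet $\mathfrak A_g$. They form a locally closed subscheme $\mathscr H$. It is of finite type, because such subschemes have only finitely many Hilbert polynomials, independently of the characteristic [Kl, Corollaire 6.11].

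Intersecting the universal subscheme with $\mathfrak A_g$ gives a flat family $\mathscr X\to\mathscr H$. Its fibers $X_\tau$, for $\tau\in\mathscr H(\overline K)$, are exactly the closed subvarieties of $\mathfrak A_g\otimes\overline K$ of degree at most $\delta$.

By a *stratum* we mean an integral locally closed subscheme $T\subset\mathscr H$ whose function field has characteristic $0$. We write $F_T$ for an algebraic closure of that field and $X_T$ for the fiber over $F_T$. All fibers over $T$ have the same dimension. We will use the following observation.

$(\dagger)$ *Suppose that a dense open subscheme $T^\circ$ is chosen in every stratum $T$. Then finitely many of the $T^\circ$ cover all points of $\mathscr H$ outside finitely many positive characteristics.*

Indeed, finitely many of them cover $\mathscr H\otimes\mathbb Q$, by Noetherian induction. The complement of their union is constructible and has no point of characteristic $0$. By Chevalley's theorem, its image in $\operatorname{Spec}\mathbb Z$ is finite.

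Three more lemmas are needed. The first two concern quotients.

**Lemma 2.4.** *Let $X'$ be a quotient of $X\subset\mathfrak A_g\otimes\overline K$. Every quotient of $X'$ is a quotient of $X$. If $X$ is generating, so is $X'$. If $X$ has dense small points, so does $X'$.*

*Proof.* The first two assertions follow from the definitions. For the third, spread out the homomorphism defining $X'$. We obtain a variety $V$, a dominant generically finite morphism $V\to X$, and a dominant morphism $V\to X'$. We also obtain a surjective homomorphism $q$ between the two abelian schemes pulled back to $V$, which respects the tautological sections.

After shrinking $V$, the even line bundle $C\mathcal L-q^*\mathcal L$ is relatively ample for some integer $C$. Hence $q$ multiplies canonical heights by at most $C$ on every fiber. The preimage in $V$ of a dense subset of $X$ is dense, and its image in $X'$ is dense as well. $\square$

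**Lemma 2.5.** *Let $T$ be a stratum, and let $X'\subset\mathfrak A_{g'}\otimes F_T$ be a quotient of $X_T$. For all geometric points $\tau$ of a dense open subset of $T$, the variety $X_\tau$ has a quotient $X'_\tau$ in $\mathfrak A_{g'}$ with the same dimension and degree as $X'$. Moreover, these quotients can be chosen with the following properties.*

1. *If $X'$ lies in the zero section, so does $X'_\tau$.*
2. *If two quotients of $X_T$ are given by $q_0,q_1$ and $(q_0,q_1)$ is an isogeny, then the same holds for the two corresponding quotients of $X_\tau$.*

*Proof.* Take $V$, its morphisms and the homomorphism $q$ over $F_T$, as in the preceding proof. In case 2, use one $V$ for both quotients. These data are of finite presentation, so they extend over an integral scheme $T'$ of finite type dominating $T$.

After shrinking $T'$, the following hold on every geometric fiber [EGA, §§8–9]. The fibers of $V$ and $X'$ are integral, their dimensions are constant, and so is the degree of the fibers of $X'$. The morphisms from $V$ remain dominant. The homomorphisms remain surjective, isogenies remain isogenies, and identities between sections persist. Finally, the image of $T'$ contains a dense open subset of $T$. $\square$

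**Lemma 2.6.** *Let $T$ be a stratum such that $X_T$ is primitive. Then there are a dense open subscheme $T^\circ\subset T$ and constants $c>0$ and $e$, independent of $K$, such that the conclusion of Theorem 1.4 holds for $X_\tau$ for every $\tau\in T^\circ(\overline K)$. If such an $X_\tau$ has dense small points, then it is constant.*

*Proof.* Shrink $T$ so that it is affine and the Chow points of the fibers are given by a morphism from $T$ to a projective space. Since $T$ lies in the Hilbert scheme, its function field is the field of definition of $X_T$. Take $m$ as in Lemma 2.2, and let $Y$ be the $m$-fold fiber power of $\mathscr X|_T$ over $T$. It is flat over $T$ with geometrically integral fibers, hence integral.

Taking products of abelian varieties gives a morphism $\sigma:Y\to\mathfrak A_{gm}$. The field $E$ of Lemma 2.2 is an algebraic closure of the function field of $Y$, so that lemma says that $\sigma$ satisfies $(\ast)$.

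Let $\varphi$ be the Segre product of the Chow point and the $m$ projections to $\mathbb P^N$. By Lemma 2.3, there are $c_0>0$ and a dense open $U\subset Y$ such that
$$\sum_{i=1}^m\widehat h(z_i)\ge c_0\Bigl(h(X_\tau)+\sum_{i=1}^m h(z_i)\Bigr) \tag{2.6}$$
for all $K$ and all $(\tau,z_1,\dots,z_m)\in U(\overline K)$.

Choose a form $\Phi$ on $(\mathbb P^N)^m$ of multidegree $(e,\dots,e)$, with $e\geq1$ and coefficients in $\mathcal O(T)$, that vanishes on $Y\setminus U$ but not on $Y$. Let $T^\circ$ be the image of $\{\Phi\ne0\}\subset Y$. It is open, by flatness.

Fix $\tau\in T^\circ(\overline K)$. Put $c=c_0/m$ and
$$\Sigma=\{z\in X_\tau(\overline K)\mid\widehat h(z)<c\,(h(X_\tau)+h(z))\}.$$
No point of $\Sigma^m$ satisfies (2.6). Thus $\Phi_\tau$ vanishes on $\Sigma^m$, although it does not vanish on $X_\tau^m$.

Let $j\ge1$ be minimal such that $\Phi_\tau$ vanishes on $\Sigma^j\times X_\tau^{m-j}$. Choose a point of $\Sigma^{j-1}\times X_\tau^{m-j+1}$ at which $\Phi_\tau$ is nonzero, and fix all of its entries except the $j$-th. We obtain a form of degree $e$ that vanishes on $\Sigma$ but not on $X_\tau$. This proves the first assertion.

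If $X_\tau$ has dense small points, the first assertion forces $h(X_\tau)=0$. The Chow point of $X_\tau$ is then $k$-rational, so $X_\tau$ is constant. $\square$

*Proof of Theorem 1.4.* Let $T$ be a stratum. If $X_T$ is primitive, take $T^\circ$ from Lemma 2.6.

Otherwise, $X_T$ has a quotient that violates (a), violates (b), or lies in the zero section of $\mathfrak A_{g'}$ with $g'>0$. The last possibility is equivalent to $X_T$ not being generating. By Lemma 2.5, there is a dense open $T^\circ$ over which no geometric fiber is primitive.

Now apply $(\dagger)$. Take $p_0$ larger than the excluded primes, and take the least $c$ and the greatest $e$ that occur for the finitely many strata used. $\square$

We can now prove the main theorem.

**Theorem 2.7** (Theorem 1.2)**.** *For all $g$ and $\delta$ there is $p_0$ with the following property. If $\operatorname{char}k=0$ or $\operatorname{char}k>p_0$, then every generating $X\subset\mathfrak A_g\otimes\overline K$ of degree at most $\delta$ with dense small points has a constant quotient $X'\subset\mathfrak A_{g'}\otimes\overline K$ with $\dim X-\dim X'\ge g-g'$.*

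*Proof.* We use induction on $g$, for all $\delta$ simultaneously. The case $g=0$ is trivial, so let $g\ge1$. By $(\dagger)$, it suffices to find, in each stratum $T$, a dense open subset over which the assertion holds outside finitely many positive characteristics. There are four cases.

*Case 1: $X_T$ is not generating.* By Lemma 2.5(1), no fiber over a suitable dense open subset is generating, and there is nothing to prove.

In the remaining cases, $\tau$ is a $\overline K$-point of the dense open subset given by Lemma 2.5 or Lemma 2.6, and $X_\tau$ is generating with dense small points.

*Case 2: $X_T$ is primitive.* By Lemma 2.6, $X_\tau$ is constant. Take $X'=X_\tau$.

*Case 3: $X_T$ has a quotient violating* (b). By Lemma 2.5, $X_\tau$ has a quotient $X_1$ in $\mathfrak A_{g_1}$, of degree independent of $\tau$, with
$$g_1<g,\qquad \dim X_\tau-\dim X_1\ge g-g_1.$$
By Lemma 2.4, $X_1$ is generating and has dense small points. Outside finitely many positive characteristics, the induction hypothesis gives a constant quotient $X'$ of $X_1$ in $\mathfrak A_{g'}$ with
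$$\dim X_1-\dim X'\ge g_1-g'.$$
Then $X'$ is a quotient of $X_\tau$, and adding the two inequalities proves the assertion.

*Case 4: $X_T$ has a quotient violating* (a). This quotient is a point of $\mathfrak A_{g_0}$ with $g_0>0$, given by some homomorphism $q_0$. By Poincaré reducibility, there is a second quotient, in $\mathfrak A_{g_1}$ with $g_1=g-g_0$, given by a homomorphism $q_1$ such that $(q_0,q_1)$ is an isogeny.

By Lemma 2.5(2), $X_\tau$ has two such quotients: a point $(A_0,a)\in\mathfrak A_{g_0}(\overline K)$, and a subvariety $X_1$ of $\mathfrak A_{g_1}\otimes\overline K$ of degree independent of $\tau$. By Lemma 2.4, both are generating and have dense small points.

In particular $\widehat h(a)=0$. Let $\operatorname{Tr}:\widetilde A_0\otimes_k\overline K\to A_0$ be the $\overline K/k$-trace, which has finite kernel. Points of height zero are sums of a torsion point and a point of $\operatorname{Tr}(\widetilde A_0(k))$ [La, Chapter 6, Theorem 5.4]. Since $a$ lies in no proper algebraic subgroup, $\operatorname{Tr}$ is an isogeny.

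A suitable multiple of the inverse of $\operatorname{Tr}$ is therefore an isogeny carrying $a$ to a $k$-point of $\widetilde A_0$. Composing with an isogeny over $k$ onto a principally polarized abelian variety, we carry $(A_0,a)$ to a point $z_0\in\mathfrak A_{g_0}(k)$.

Since $g_1<g$, outside finitely many positive characteristics $X_1$ has a constant quotient $X_1'$ in $\mathfrak A_{g_1'}$ with $\dim X_1-\dim X_1'\ge g_1-g_1'$. Put $g'=g_0+g_1'$, and let $X'$ be the closure of the image of $\{z_0\}\times X_1'$ under the product morphism $\mathfrak A_{g_0}\times\mathfrak A_{g_1'}\to\mathfrak A_{g'}$. Then $X'$ is constant. It is a quotient of $X_\tau$, because $(q_0,q_1)$ is surjective. Finally,
$$\dim X_\tau-\dim X'\ge\dim X_1-\dim X_1'\ge g_1-g_1'=g-g'.$$

The four cases are exhaustive, which completes the induction. $\square$

## References

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun and T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

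[CGHX] S. Cantat, Z. Gao, P. Habegger and J. Xie, *The geometric Bogomolov conjecture*, Duke Math. J. 170 (2021).

[DM] L. DeMarco and N. M. Mavraki, *Variation of canonical height and equidistribution*, Amer. J. Math. 142 (2020).

[DGH1] V. Dimitrov, Z. Gao and P. Habegger, *Uniformity in Mordell–Lang for curves*, Ann. of Math. 194 (2021).

[DGH2] V. Dimitrov, Z. Gao and P. Habegger, *A consequence of the relative Bogomolov conjecture*, J. Number Theory 230 (2022).

[EGA] A. Grothendieck, *Éléments de géométrie algébrique IV, troisième partie*, Publ. Math. IHÉS 28 (1966).

[Ga] Z. Gao, *Generic rank of Betti map and unlikely intersections*, Compos. Math. 156 (2020).

[GGK] Z. Gao, T. Ge and L. Kühne, *The uniform Mordell–Lang conjecture*, arXiv:2105.15085.

[GH1] Z. Gao and P. Habegger, *Heights in families of abelian varieties and the geometric Bogomolov conjecture*, Ann. of Math. 189 (2019).

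[GH2] Z. Gao and P. Habegger, *The relative Manin–Mumford conjecture*, arXiv:2303.05045.

[Gu] W. Gubler, *The Bogomolov conjecture for totally degenerate abelian varieties*, Invent. Math. 169 (2007).

[Kl] S. Kleiman, *Les théorèmes de finitude pour le foncteur de Picard*, SGA 6, Exposé XIII, Lecture Notes in Math. 225, Springer, 1971.

[Kü] L. Kühne, *The relative Bogomolov conjecture for fibered products of elliptic curves*, arXiv:2103.06203.

[La] S. Lang, *Fundamentals of Diophantine Geometry*, Springer, 1983.

[LLY] A. Lin, F. Lu and J. W. Yap, *Uniform height gaps in arbitrary characteristics*, arXiv:2610.11905.

[MFK] D. Mumford, J. Fogarty and F. Kirwan, *Geometric Invariant Theory*, third edition, Springer, 1994.

[XY] J. Xie and X. Yuan, *Geometric Bogomolov conjecture in arbitrary characteristics*, Invent. Math. 229 (2022).

[Ya] K. Yamaki, *Geometric Bogomolov conjecture for nowhere degenerate abelian varieties of dimension 5 with trivial trace*, Math. Res. Lett. 24 (2017).

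[Yu] X. Yuan, *Arithmetic bigness and a uniform Bogomolov-type result*, arXiv:2108.05625.

[Zh] S.-W. Zhang, *Small points and Arakelov theory*, Proceedings of the ICM (Berlin, 1998), Vol. II.
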